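\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{question}[teo]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\uH}{\underline{H}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\ch}{ch}

\title{The failure of Lusztig's conjecture in types $E_7$ and $E_8$\\ and in every rank greater than seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

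\begin{document}
\maketitle

\begin{abstract}
We show that Lusztig's character formula fails, in some characteristic larger than the Coxeter number, for the groups of type $E_7$ and $E_8$ and for every simple group of rank at least $8$. The primes we find divide Schubert coefficients of certain products of roots, and they can be computed by hand.
\end{abstract}

\section{Introduction}

Let $G$ be a complex simple group of adjoint type, with root system $\Phi$ and Coxeter number $h$. Let $G^\vee_\kk$ be its Langlands dual over an algebraically closed field $\kk$ of characteristic $p>h$. Lusztig \cite{Lus} proposed a formula, recalled in \eqref{LCF} below, for the simple characters in the principal block of $G^\vee_\kk$. We consider his conjecture in the form due to Kato \cite{Kat}, which asks for this formula to hold for all restricted highest weights.

\begin{dfn}
A prime $p>h$ is \emph{exceptional} for $\Phi$ if Lusztig's formula fails for some simple $G^\vee_\kk$-module with restricted highest weight.
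\end{dfn}

Each root system has finitely many exceptional primes \cite{AJS}. Fiebig \cite{Fie} bounded them by showing that the conjecture follows from a local hard Lefschetz theorem, with coefficients in $\kk$, for affine Schubert varieties. With this application in view, Patimo \cite{Pat} proved that $H^*(G/B,\kk)$ has a hard Lefschetz class whenever $p>|\Phi^+|$.

In the other direction, Williamson \cite{W1,W2} showed that the exceptional primes of $SL_n$ grow at least exponentially with $n$. This disproves the conjecture for classical groups of large rank. His examples come from finite flag varieties, and those he tabulates reach the range $p>h$ only in rank about twenty. So they give no information on the exceptional groups. Recent work shows that $p$-torsion is ubiquitous when $p$ is fixed and the rank grows \cite{BT}, and gives a small counterexample to the related conjecture of James \cite{Spe}. As far as we know, no counterexample to Lusztig's conjecture has been found in exceptional type.

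\begin{question}\label{question}
Which root systems have an exceptional prime?
\end{question}

We prove that every irreducible root system with more than $36$ positive roots has one. In particular the conjecture is false for $E_7$ and $E_8$. It is also false for $SL_9$, and already in rank $6$ for type $D_6$.

As in \cite{W2}, we detect torsion by an Euler class on a smooth fibre of a Bott--Samelson map. The new point is to work in the affine flag variety, and to combine an affine wall crossing for a Levi subgroup $L$ with a finite wall crossing for $G$. In type $A$ the first of these produces the class of a generic torus orbit closure in a partial flag variety of $L$. This class has large Schubert coefficients even when $L$ is small.

\subsection*{Structure of the paper}

In \S2 we state our main result, Theorem \ref{main}, and the criterion on which it rests, Theorem \ref{criterion}. In \S3 we work out what Lusztig's formula implies for parity sheaves. In \S4 we construct a gallery of alcoves. In \S5 we study a fibre of the corresponding Bott--Samelson map and prove the criterion. The computations are in \S6, and \S7 concludes the proof of Theorem \ref{main}.

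\section{Main result}

Fix $T\subset B\subset G$, with simple roots $\Delta$ and Weyl group $W$. The affine Weyl group $W_a=W\ltimes\Z\Phi^\vee$ acts on $V=\mathbb{R}\Phi^\vee$, with fundamental alcove $A=\{0<\alpha<1\text{ for all }\alpha\in\Phi^+\}$. An alcove is \emph{restricted} if $0<\alpha<1$ on it for all $\alpha\in\Delta$. Let $W^+$ be the set of $y\in W_a$ such that $yA$ is dominant. We write $y\cdot0$ for the $p$-dilated dot action and $\chi$ for Weyl characters of $G_\kk^\vee$. For $y\in W^+$, Lusztig's formula is
\begin{equation}\label{LCF}
\ch L(y\cdot0)=E_y:=\sum_{z\in W^+}(-1)^{\ell(y)-\ell(z)}P_{w_0z,w_0y}(1)\,\chi(z\cdot0).
\end{equation}
The weight $y\cdot 0$ is restricted if and only if the alcove $yA$ is.

\begin{teo}\label{main}
A root system of type
\[
A_n\ (n\geq8),\qquad B_n,\ C_n\ (n\geq7),\qquad D_n\ (n\geq6),\qquad E_7\qquad\text{or}\qquad E_8
\]
has an exceptional prime. The primes $p$ in Table \ref{table} are exceptional for the indicated root systems.
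\end{teo}

\begin{table}[h]
\caption{}\label{table}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$\Phi$ & $h$ & $|\kappa|$ & $p$\\ \hline
$A_8$ & $9$ & $34$ & $17$\\
$B_7$ & $14$ & $17$ & $17$\\
$C_7$ & $14$ & $68$ & $17$\\
$D_6$ & $10$ & $13$ & $13$\\
$E_7$ & $18$ & $82$ & $41$\\
$E_8$ & $30$ & $302$ & $151$\\ \hline
\end{tabular}
\end{center}
\end{table}

We now define the numbers $\kappa$. Let $L$ and $M$ be standard Levi subgroups of $G$. We allow $L=G$ and $M=T$. A subscript $L$ or $M$ refers to the corresponding object for these groups, and $w_L$ is the longest element of $W_L$. Characters of $T$ define classes in $H^2(L/B_L,\Z)$, normalized so that the Chern roots of the tangent bundle are the elements of $\Phi_L^+$. For $u\in W_L$ let $\Sch_u\in H^{2\ell(u)}(L/B_L,\Z)$ be the Schubert class.

Choose $b\in V$ with $0\leq\alpha(b)\leq1$ for all $\alpha\in\Phi_L^+$, and set
\[
I=\{\alpha\in\Phi_L^+\mid\alpha(b)=1\},\qquad J=\Phi_M^+\setminus\Phi_L,\qquad
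e_I=\prod_{\alpha\in I}\alpha,\qquad e_J=\prod_{\alpha\in J}\alpha .
\]
Let $Q\supset B_L$ be a parabolic subgroup of $L$ whose Weyl group $W_Q$ preserves $I$ and $J$.

\begin{teo}\label{criterion}
Let $u\in W_L$ be minimal both in $uW_Q$ and in $uW_{L\cap M}$, with $\ell(u)+|I|+|J|=\dim L/Q$. Assume that the integer
\[
\kappa=\int_{L/Q}e_I\,e_J\,\Sch_u
\]
is not zero. Then every prime $p>h$ which divides $\kappa$ is exceptional for $\Phi$.
\end{teo}

The number $\kappa$ depends only on data in the Dynkin diagram of $\Delta_L\cup\Delta_M$. One computation therefore applies to all root systems containing this diagram.

\begin{rmk}
Lusztig originally stated \eqref{LCF} for weights in the Jantzen region. This region contains all restricted weights when $p\geq2h-3$. So the rows $A_8$, $E_7$ and $E_8$ of Table \ref{table} contradict the original statement as well.
\end{rmk}

\begin{rmk}
By \cite{Fie}, Fiebig's local hard Lefschetz property fails at every exceptional prime. In type $E_8$ we have $151>|\Phi^+|=120$. Thus it fails in a characteristic in which hard Lefschetz holds for $G/B$ by \cite{Pat}.
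\end{rmk}

\begin{rmk}
We do not settle Question \ref{question} for the finitely many root systems missing from Theorem \ref{main}. These include $E_6$ and $F_4$.
\end{rmk}

\section{Lusztig's formula and parity sheaves}

Let $K=G[[t]]$, let $\cI\subset K$ be the Iwahori subgroup of the alcove $A$, and let $\Fl=G((t))/\cI$. We identify the components of $\Fl$ with one another using the normalizer of $\cI$. The $K$-orbits in a component are then indexed by $W^+$, or by dominant alcoves.

Let $\cE_y$ be the indecomposable parity sheaf with coefficients in $\kk$ attached to $y\in W^+$ \cite{JMW}. Its character can be written in the Kazhdan--Lusztig basis as
\[
\ch\cE_y=\sum_{z\in W^+}a_{z,y}\,\uH_{w_0z},\qquad a_{z,y}\in\N[v^{\pm1}],\quad a_{y,y}=1 .
\]

For $p\geq2h-1$ the next proposition follows from the work of Riche and Williamson \cite{RW}. To treat all $p>h$ we use the graded Finkelberg--Mirkovi\'c conjecture, proved by Achar and Riche \cite[\S11]{AR2}. It gives an exact functor from Iwahori-constructible mixed perverse sheaves on the affine Grassmannian to $G^\vee_\kk$-modules. This functor forgets Tate twists, and it sends the standard and the simple object labelled by $y$ to the Weyl module and the simple module of highest weight $y\cdot0$.

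\begin{prop}\label{restricted}
Assume that $p>h$ is not exceptional. If $yA$ is restricted, then $\ch\cE_y=\uH_{w_0y}$.
\end{prop}

\begin{proof}
We argue by induction on $\ell(y)$, the case $y=1$ being clear. Choose a simple reflection $s$ with $ys<y$. The alcove $ysA$ lies on a minimal gallery from $A$ to $yA$, so it is restricted. Hence $\cE_y$ is a summand of a parity complex with character $\uH_{w_0ys}\uH_s$. It follows that all $a_{z,y}$ lie in $\N$, and that they vanish unless $\ell(z)\equiv\ell(y)\pmod 2$.

Descend $\cE_y$ to the affine Grassmannian $K\backslash G((t))$. Its stalks and costalks have the same graded dimensions as those of a sum of intersection cohomology complexes over $\Q$. So it is a perverse object of the mixed derived category of \cite{AR1}. Taking Euler characteristics of stalks shows that the corresponding $G_\kk^\vee$-module has character $\sum_za_{z,y}E_z$.

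Suppose that $a:=a_{z,y}\neq0$ for some $z<y$, and take $z$ maximal. Since $E_y=\ch L(y\cdot0)$, the simple object $\IC_z$ and its twists occur exactly $a$ times in $\cE_y$.

Now restrict $\cE_y$ to the union $U$ of the cells labelled by $z'$ with $z\leq z'\leq y$. This is an open subset of its support, so $\cE_y|_U$ is still indecomposable \cite{JMW}. Let $i$ be the inclusion of the closed cell of $U$. Then $i_*{}^p\!H^0i^!\cE_y$ is a subobject of $\cE_y|_U$ and $i_*{}^p\!H^0i^*\cE_y$ is a quotient. Both are sums of $a$ copies of $\IC_z$. The map from the first to the second is zero, since otherwise $\IC_z$ would split off. Thus $\IC_z$ occurs at least $2a$ times, a contradiction.
\end{proof}

We write $\uparrow$ for the strong linkage order on the weights of $G^\vee_\kk$.

\begin{prop}\label{translate}
Assume that $p>h$ is not exceptional and that $a_{z,y}\neq0$. Then there are a restricted alcove $C$ and dominant coweights $\nu'\uparrow\nu$ such that $zA=C+\nu'$ and $yA=C+\nu$.
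\end{prop}

\begin{proof}
Write $yA=C+\nu$ with $C$ restricted and $\nu$ dominant. We use two known results.

First, over $\Q$, the convolution of the spherical intersection cohomology complex of $\nu'$ with the one labelled by $C$ is the one labelled by $C+\nu'$ \cite{ABBGM,AR3}.

Second, the spherical parity sheaf of $\nu$ over $\kk$ is perverse, and geometric Satake sends it to the tilting module $T(\nu)$ \cite{MR}. Its character is therefore the sum of the spherical Kazhdan--Lusztig elements indexed by the Weyl factors $\nu'$ of $T(\nu)$. These satisfy $\nu'\uparrow\nu$ \cite[II.6, II.E]{Jan}.

Convolve this parity sheaf with the one labelled by $C$. The result is a parity complex having $\cE_y$ as a summand. By Proposition \ref{restricted}, its character involves only the Kazhdan--Lusztig elements of the alcoves $C+\nu'$ with $\nu'\uparrow\nu$. All its summands have nonnegative coefficients in this basis, and the claim follows.
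\end{proof}

\section{A gallery and its foldings}

Fix data as in Theorem \ref{criterion}. The automorphism $-w_L$ of $\Phi$ preserves $\Delta_L$, and transporting all the data by it does not change $\kappa$. We may therefore assume, in this section and the next, that $\Delta_M$ is contained in the simple system
\[
\Delta'=-w_L\Delta=w_Lw_0\Delta
\]
instead of $\Delta$. The set $J$ then consists of the roots in $\N\Delta_M\setminus\Phi_L$.

Put $\Psi=\Phi^+\setminus\Phi_L$ and $\zeta=\sum_{\alpha\in\Psi}\alpha$. The form $\zeta$ vanishes on the simple coroots of $L$ and is positive on the other simple coroots. We call $\xi\in V$ \emph{ascending} if $\alpha(\xi)>0$ for all $\alpha\in\Psi$.

\begin{lemma}\label{ascending}
If $\xi$ is ascending and $w\in W$, then $\zeta(w\xi)\leq\zeta(\xi)$, with equality only for $w\in W_L$.
\end{lemma}

\begin{proof}
Since $\Psi$ is $W_L$-stable, we may assume that $\xi$ is dominant. Apply to $\xi$ the letters of a reduced expression for $w$. Each letter subtracts a nonnegative multiple of its simple coroot. For the first letter outside $W_L$ this multiple is positive.
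\end{proof}

Let $A_L=\{0<\alpha<1\text{ for all }\alpha\in\Phi_L^+\}\subset V$. Choose $\lambda\in\Z\Phi^\vee$ annihilated by $\Phi_L$ and such that $\lambda/2\pm b$ are ascending. Perturb $b+\lambda/2$ slightly, by a vector annihilated by $\Phi_L$, to a point $c$ with $\alpha(c)\notin\Z$ for all $\alpha\in\Psi$. Let $\gamma$ be the broken line
\[
0\longrightarrow c_1\longrightarrow c\longrightarrow c_2\longrightarrow\lambda,
\]
where $c_1$ and $c_2$ are generic points of $A_L$ close to $c/2$ and $(c+\lambda)/2$.

All the directions of $\gamma$ are ascending. Apart possibly from $0$, $c$ and $\lambda$, it lies in $A_L$. It crosses exactly the hyperplanes
\begin{equation}\label{walls}
\{\alpha=d\},\qquad\alpha\in\Psi,\quad d\in\Z,\quad 0<d<\alpha(\lambda),
\end{equation}
once each and one at a time. It starts in $A$ and ends in $zA$, where
\[
z=t_\lambda w_Lw_0\in W^+ .
\]
The walls of $zA$ through $\lambda$ correspond to the roots in $\Delta'$.

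We define points $q_0,\ldots,q_m$ and alcoves $C_0,\ldots,C_m$ as follows.
\begin{itemize}
\item Let $q_0=0$. Let $q_1,\ldots,q_r$ be the points where $\gamma$ meets the hyperplanes \eqref{walls}, together with $c=q_j$, in their order along $\gamma$. We call the indices $1\leq i\leq r$ with $i\neq j$ \emph{crossings}.
\item Let $q_{r+1}$ be a generic point of the face of $zA$ cut out by the walls through $\lambda$ which correspond to $\Delta_M$.
\item Choose a reduced expression $w_Lu=s_ms_{m-1}\cdots s_{r+2}$ in $W_L$. For $i\geq r+2$, let $q_i$ be a generic point of the wall of $zA$ fixed by $s_i$.
\item For $i\leq r$ let $C_i$ be the alcove containing $\gamma$ just after $q_i$. For $i>r$ let $C_i=zA$.
\end{itemize}
For $i\geq 1$ the point $q_i$ lies in the closures of $C_{i-1}$ and $C_i$. Let $W_i\subset W_a$ be the stabilizer of $q_i$. The group $W_j$ is the stabilizer of $b$ in the affine Weyl group of $L$.

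The next lemma is proved by folding $\gamma$, as in the path and gallery models (see \cite{GL}).

\begin{lemma}\label{folding}
Let $g=\tau_0\tau_1\cdots\tau_m$ with $\tau_i\in W_i$, and assume $\zeta(g\lambda)\geq\zeta(\lambda)$. Then $\tau_0\in W_L$, and $\tau_i=1$ for every crossing $i$. Moreover $g\lambda-\lambda\in\Z\Phi_L^\vee$, and $|\alpha(g\lambda)|\leq2$ for all $\alpha\in\Phi_L$.
\end{lemma}

\begin{proof}
Cut $\gamma$ at $q_1,\ldots,q_r$, and apply $\tau_0\cdots\tau_i$ to the piece starting at $q_i$. As $\tau_i$ fixes $q_i$, we get a continuous path. It goes from $0$ to $g\lambda$, because $\tau_i$ fixes $\lambda$ for $i>r$.

By Lemma \ref{ascending}, $\zeta$ increases along each new piece by at most as much as along the old one. The hypothesis forces equality everywhere. So the linear part of $\tau_0\cdots\tau_i$ lies in $W_L$ for all $i\leq r$. At a crossing, the only nontrivial element of $W_i$ has linear part outside $W_L$. This proves the first assertion.

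If $\bar\tau_j\in W_L$ is the linear part of $\tau_j$, we obtain
\[
g\lambda=\tau_0\tau_j\lambda=\lambda+\tau_0\tau_j(0)=\lambda+\tau_0(b-\bar\tau_jb).
\]
The rest follows because $\tau_j(0)\in\Z\Phi_L^\vee$ and $|\alpha(b)|\leq1$ for $\alpha\in\Phi_L$.
\end{proof}

\section{The fibre and its normal bundle}

Let $\cP_i$ be the parahoric subgroup of $q_i$ and $\cI_i$ the Iwahori subgroup of $C_i$. Thus $\cP_0=K$ and $\cI_m=z\cI z^{-1}$. Consider the generalized Bott--Samelson map
\[
\pi:Z=\cP_0\times^{\cI_0}\cP_1\times^{\cI_1}\cdots\times^{\cI_{m-1}}\cP_m/\cI_m\longrightarrow\Fl,\qquad[p_0,\ldots,p_m]\mapsto p_0\cdots p_mz\cI .
\]
The variety $Z$ is smooth and projective, and its $T$-fixed points are the $[\tau_0,\ldots,\tau_m]$ with $\tau_i\in W_i$. The map $\pi$ is $K$-equivariant, and $\pi_*\kk_Z$ is a direct sum of shifts of the $\cE_y$ \cite[\S4.1]{JMW}.

All the $C_i$ lie in $A_L$, so $L\cap\cI_i=B_L$. Hence $L_i=L\cap\cP_i$ is a standard parabolic subgroup of $L$. We have $L_0=L$, and $L_i=B_L$ at crossings. The Weyl group of $L_j$ is the stabilizer of $c$ in $W_L$, that of $L_{r+1}$ is $W_{L\cap M}$, and that of $L_i$ is $\{1,s_i\}$ for $i\geq r+2$. We obtain a smooth closed subvariety
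\[
Y=L_0\times^{B_L}L_1\times^{B_L}\cdots\times^{B_L}L_m/B_L\subset Z,
\]
with maps $\phi_i:Y\to L/B_L$ given by $[p_0,\ldots,p_m]\mapsto p_0\cdots p_iB_L$.

\begin{lemma}\label{fibre}
The fibre $F=\pi^{-1}(z\cI)$ is the fibre of $\phi_m$ over the base point. In particular it is a tower of flag bundles.
\end{lemma}

\begin{proof}
It suffices to show that $F\subset Y$. A $T$-fixed point of $F$ satisfies $\tau_0\cdots\tau_m=1$. By Lemma \ref{folding}, $\tau_0\in W_L$ and $\tau_i=1$ at crossings. Then $\tau_j$ fixes $\lambda$, so $\tau_j\in W_L$, and finally $\tau_{r+1}\in W_L$. Hence $F^T\subset Y$.

Let $\C^*$ act through the cocharacter $\lambda$, whose centralizer is $L$. The component $Z_L$ of $Z^{\C^*}$ containing $Y$ is obtained by replacing each $\cP_i$ and $\cI_i$ with its intersection with $L((t))$. Every component of $F^{\C^*}$ contains a $T$-fixed point, and so lies in $Z_L$. The two limits of a nontrivial $\C^*$-orbit lie in different components of $Z^{\C^*}$, because an equivariant ample line bundle has different weights at them. Therefore $F\subset Z_L$.

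For a point $[p_0,\ldots,p_m]$ of $Z_L$ with all $p_i\in L((t))$, we have $p_i\in L[[t]]$ for $i\neq j$. If the point is in $F$, the product $p_0\cdots p_m$ also lies in $L[[t]]$. So $p_j\in L[[t]]$, and the point belongs to $Y$.
\end{proof}

Let $S$ be a normal slice in $\pi(Z)$ to the $K$-orbit at $z\cI$, and let $N$ be the normal bundle of $F$ in the smooth variety $\pi^{-1}(S)$. Write $\phi$ for the restriction to $F$ of $\phi_j=\cdots=\phi_r$.

\begin{lemma}\label{euler}
The Euler class of $N$ is $\pm\phi^*(e_Ie_J)$.
\end{lemma}

\begin{proof}
The normal bundle of $F$ in $Y$ is trivial of rank $|\Phi_L^+|$. The normal bundle of $\pi^{-1}(S)$ in $Z$ is trivial along $F$, of rank $|\Phi^+|+\ell(z)$. So $N$ has the same Chern classes as $N_{Y/Z}|_F$, and its rank is smaller by $|\Psi|+\ell(z)$.

Consider the relative tangent bundle of the $i$-th step of $Z$, restricted to $Y$. Its Chern roots are the $\phi_i^*\alpha$, where $\alpha$ runs over the linear parts of the affine roots which vanish at $q_i$ and are positive on $C_i$. Those in $\Phi_L^+$ account for the tangent bundle of $Y$. The others are:
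\begin{itemize}
\item the roots in $\Psi$, for $i=0$;
\item the root $\alpha$, for a crossing of a hyperplane $\{\alpha=d\}$ in \eqref{walls};
\item the roots in $-I$ for $i=j$, and the roots in $J$ for $i=r+1$.
\end{itemize}
There are $\ell(z)$ crossings, so $N$ has rank $|I|+|J|$.

The steps $i<j$ contribute each $\alpha\in\Psi$ exactly $\lceil\alpha(c)\rceil$ times, through the map $\phi_0=\cdots=\phi_{j-1}$. This multiset is invariant under the Weyl group of $L_j$, and $\phi_{j-1}$ and $\phi_j$ induce the same map to $L/L_j$. So we may replace $\phi_0$ by $\phi$ in the total Chern class. The step $0$ and all the crossings then contribute
\[
\phi^*\prod_{\alpha\in\Psi}(1+\alpha)^{\alpha(\lambda)} .
\]
This equals $1$, since the product is a $W_L$-invariant polynomial. Similarly $J$ is $W_{L\cap M}$-invariant, so we may replace $\phi_{r+1}$ by $\phi$. We are left with
\[
c(N)=\phi^*\Big(\prod_{\alpha\in I}(1-\alpha)\prod_{\alpha\in J}(1+\alpha)\Big).\qedhere
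\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
The image of $\phi$ is $L_mL_{m-1}\cdots L_{r+1}/B_L$. As $w_Lu$ is maximal in its $W_{L\cap M}$-coset, this is the Schubert variety of $w_Lu$. Its image $X\subset L/Q$ has class $\Sch_u$ and dimension $|I|+|J|$. The class $e_Ie_J$ comes from $H^*(L/Q,\Z)$, and its restriction to $X$ is $\kappa$ times a generator of the top cohomology. The pullback of this generator along the surjection of projective varieties $F\to X$ is nonzero over $\Q$. By Lemma \ref{euler}, the Euler class $e(N)$ is nonzero over $\Q$ and zero over $\kk$.

Over any field, the number of summands of the direct image of the constant sheaf on $Z$ which are shifts of the parity sheaf labelled by $z$ is the total rank of the intersection form on $H_*(F)$ \cite[\S3]{JMW}. Since $F$ is smooth, this is the rank of multiplication by $e(N)$ on $H^*(F)$ (compare \cite[\S3]{W2}). Hence $\uH_{w_0z}$ occurs in the character of $\pi_*\kk_Z$, which is the same as that of $\pi_*\Q_Z$, while no shift of $\cE_z$ is a summand of $\pi_*\kk_Z$. So there is a summand $\cE_y$, up to shift, with $y\neq z$ and $a_{z,y}\neq0$. The point $y\cI$ is in the image of $\pi$. Therefore $y=gz$ for some $g=\tau_0\cdots\tau_m$ with $\tau_i\in W_i$.

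Suppose that $p$ is not exceptional. By Proposition \ref{translate} we have $zA=C+\nu'$ and $yA=C+\nu$ with $\nu'\uparrow\nu$. Thus $g$ is the translation by $\nu-\nu'$, which is a nonzero sum of positive coroots. Lemma \ref{folding} applies and gives
\[
\nu-\nu'\in\Z\Phi_L^\vee,\qquad \alpha(\nu-\nu')\leq2\quad\text{for all }\alpha\in\Phi_L^+ .
\]
By the first property, a strong linkage chain from $\nu$ to $\nu'$ uses only roots of $L$. So $\nu$ and $\nu'$ are conjugate under the $p$-dilated dot action of the affine Weyl group of $L$.

On the other hand, $zA\subset A_L$ implies that $\Phi_L$ annihilates $\nu'$. By the second property,
\[
0<\alpha(\nu'+\rho^\vee)\leq\alpha(\nu+\rho^\vee)\leq2+(h-1)\leq p\qquad\text{for all }\alpha\in\Phi_L^+ .
\]
So $\nu$ and $\nu'$ lie in the closed fundamental alcove for this action, which is a fundamental domain. We conclude that $\nu=\nu'$, a contradiction.
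\end{proof}

\section{Schubert calculus on a torus orbit closure}

From now on $\Delta_M\subset\Delta$ again, and $L$ has type $A_{n-1}$. We write $H^*(L/B_L,\Z)$ as the usual quotient of $\Z[x_1,\ldots,x_n]$, with simple roots $\alpha_a=x_a-x_{a+1}$. The classes $\Sch_u$ are then given by Schubert polynomials. We use $e_a$, $h_a$ and $s_\mu$ for the elementary, complete and Schur polynomials. The variety of flags in $\C^n$ with dimensions $d_1<d_2<\cdots$ is denoted by $Fl(d_1,d_2,\ldots)$.

Fix $1\leq k\leq n-2$. We take $b$ with $\alpha_k(b)=\alpha_{k+1}(b)=1/2$ and $\alpha_a(b)=0$ otherwise, so that
\[
e_I=\prod_{a\leq k}\ \prod_{a'\geq k+2}(x_a-x_{a'}).
\]
This is the class of a generic torus orbit closure in $Fl(k,k+1)$, although we do not need this fact. The next formula is a variant of a formula of Klyachko \cite{Kly}; see also \cite{NT}.

\begin{lemma}\label{klyachko}
Let $f\in\Q[x_1,\ldots,x_{k+1}]$ be homogeneous of degree $n-1$ and symmetric in $x_1,\ldots,x_k$. Let $f_i$ be its value at the point $(0^i,1^{k+1-i})$. Then
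\[
\int_{Fl(k,k+1)}e_I\,f=\sum_{i=0}^k(-1)^i\binom ni f_i .
\]
\end{lemma}

\begin{proof}
By linearity we may take for $f$ the part of degree $n-1$ of $\varphi(x_1)\cdots\varphi(x_k)\psi(x_{k+1})$, for polynomials $\varphi$ and $\psi$. By torus localization, the integral is the coefficient of $q^k$ in
\[
\sum_{a=1}^n\psi(t_a)\prod_{a'\neq a}\frac{1-q\varphi(t_{a'})}{t_a-t_{a'}}
=\prod_{a=1}^n\big(1-q\varphi(t_a)\big)\cdot\sum_{a=1}^n\frac{\psi(t_a)/(1-q\varphi(t_a))}{\prod_{a'\neq a}(t_a-t_{a'})},
\]
evaluated at $t_1=\cdots=t_n=0$. The last sum is a divided difference. Its value at zero is the coefficient of $t^{n-1}$ in $\psi(t)/(1-q\varphi(t))$. So the integral is the coefficient of $t^{n-1}$ in $\sum_{i=0}^k(-1)^i\binom ni\varphi(0)^i\varphi(t)^{k-i}\psi(t)$, as claimed.
\end{proof}

In each case below, $L/Q$ is $Fl(k,k+1)$ or $Fl(d,k,k+1)$ with $d<k$. We compute $\kappa$ by applying Lemma \ref{klyachko} to the pushforward $f$ of $e_J\Sch_u$ to $Fl(k,k+1)$. For $d=1$, the pushforward of $x_1^a$ is $h_{a-k+1}(x_1,\ldots,x_k)$. Equivalently, the pushforward of a polynomial $g(x_1)$ is
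\begin{equation}\label{residue}
\sum\operatorname{Res}\frac{g(t)\,dt}{(t-x_1)\cdots(t-x_k)} .
\end{equation}

In types $B_n$, $C_n$, $D_n$ and $E_n$ there is one simple root $\beta$ outside $\Delta_L$. We number the $\alpha_a$ so that the class of $-\beta$ is, respectively,
\[
x_1,\qquad2x_1,\qquad x_1+x_2,\qquad x_1+x_2+x_3 .
\]
We ignore the overall sign of $e_J$. The minimality condition on $u$ says that $\Sch_u$ is invariant under $W_Q$ and $W_{L\cap M}$, which will be evident in each case.

\medskip\noindent\textbf{Case $E_8$.} Take $n=8$, $k=4$, $L/Q=Fl(4,5)$ and $\Delta_M=\{\beta,\alpha_1,\alpha_2,\alpha_3\}$. Then
\[
e_J=\prod_{a=1}^4(x_1+x_2+x_3+x_4-x_a).
\]
For $u=12365478$ we have $\Sch_u=s_{21}(x_1,\ldots,x_4)+h_2(x_1,\ldots,x_4)\,x_5$. At the points with $i=0,1,2$, the values of $e_J$ are $81,24,4$ and those of $\Sch_u$ are $30,14,5$. For $i\geq3$ the value of $e_J$ is zero. Hence
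\[
\kappa=81\cdot30-8\cdot24\cdot14+28\cdot4\cdot5=302=2\cdot151 .
\]

\medskip\noindent\textbf{Case $E_7$.} Take $n=7$, $k=4$, $L/Q=Fl(1,4,5)$, $\Delta_M=\{\beta,\alpha_2,\alpha_3,\alpha_4\}$ and $u=3124657$. With $\sigma=x_1+\cdots+x_5$ we have
\[
e_J=\prod_{2\leq a<a'\leq5}(x_1+x_a+x_{a'}),\qquad\Sch_u=x_1^2\,\sigma .
\]
Put $t=x_1$ and $\epsilon_a=e_a(x_2,\ldots,x_5)=\sum_l(-t)^le_{a-l}(x_1,\ldots,x_5)$. Grouping the six factors into complementary pairs gives
\[
e_J=(t\sigma)^3+2\epsilon_2(t\sigma)^2+(\epsilon_2^2+\epsilon_1\epsilon_3-4\epsilon_4)\,t\sigma+\epsilon_1\epsilon_2\epsilon_3-\epsilon_1^2\epsilon_4-\epsilon_3^2 .
\]
This is a polynomial $R(t)$ whose coefficients are symmetric in $x_1,\ldots,x_5$. At the point $(0^i,1^{5-i})$ we have $e_a(x_1,\ldots,x_5)=\binom{5-i}{a}$, and \eqref{residue} becomes
\[
f_i=(5-i)\sum\operatorname{Res}\frac{t^2R(t)\,dt}{t^i(t-1)^{4-i}} .
\]
Writing $\theta=t-1$, we find the following.
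\begin{center}
\begin{tabular}{|c|l|r|r|}
\hline
$i$ & $R$ near the poles & $\sum\operatorname{Res}$ & $f_i$\\ \hline
$0$ & $729+729\theta+405\theta^2+135\theta^3+O(\theta^4)$ & $1674$ & $8370$\\
$1$ & $216+288\theta+204\theta^2+O(\theta^3)$ & $492$ & $1968$\\
$2$ & $48+96\theta+O(\theta^2)$ & $96$ & $288$\\
$3$ & $R(1)=8$, \ $R(0)=0$ & $8$ & $16$\\
$4$ & $O(t^3)$ & $0$ & $0$\\ \hline
\end{tabular}
\end{center}
Hence
\[
\kappa=8370-7\cdot1968+21\cdot288-35\cdot16=82=2\cdot41 .
\]

\medskip\noindent\textbf{Cases $D_6$ and $D_7$.} Take $k=3$, $L/Q=Fl(1,3,4)$ and $\Delta_M=\{\beta,\alpha_2\}$. Then
\[
e_J=(x_1+x_2)(x_1+x_3)=x_1^2+e_2(x_1,x_2,x_3).
\]
The pushforward of $e_Jx_1^a$ is $g_a=h_a+e_2h_{a-2}$, in the variables $x_1,x_2,x_3$. For $a\geq1$ its values at the four points are $2a^2+1$, $2a$, $1$, $0$.

For $n=6$ take $u=412635$. Monk's rule for $x_1\Sch_{312645}$ gives $\Sch_u=x_1^3h_2(x_1,\ldots,x_4)-x_1^5$. So $f=g_3h_2(x_1,\ldots,x_4)-g_5$, with values $139,26,2,0$, and
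\[
\kappa=139-6\cdot26+15\cdot2=13 .
\]
For $n=7$ take $u=5231467$, so that $\Sch_u=x_1^4x_2x_3$. Then $f=x_1x_2x_3\,g_3$ and $\kappa=19$.

\medskip\noindent\textbf{Cases $B_7$, $C_7$, $B_8$ and $C_8$.} Take $k=3$, $L/Q=Fl(2,3,4)$ and $\Delta_M=\{\beta,\alpha_1\}$. In type $B$ we have $e_J=x_1x_2(x_1+x_2)$, whose pushforward is $x_1+x_2+x_3$. In type $C$ both $e_J$ and $\kappa$ are multiplied by $4$.

For $n=7$ take $\Sch_u=s_{32}(x_1,x_2,x_3)$, with values $15,2,0,0$. In type $B_7$ we get
\[
\kappa=3\cdot15-7\cdot2\cdot2=17 .
\]
For $n=8$ take $u=14632578$. Then $\Sch_u=s_{321}(x_1,x_2,x_3)+s_{32}(x_1,x_2,x_3)\,x_4$, with values $23,2,0,0$. In type $B_8$ we get $\kappa=3\cdot23-8\cdot2\cdot2=37$.

\medskip\noindent\textbf{Case $A_8$.} Take $M=T$, $n=9$, $k=3$, $L/Q=Fl(3,4)$ and $u=137624589$. This permutation is vexillary with code $(0,1,4,3)$, so $\Sch_u$ is the flagged Schur polynomial
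\[
\Sch_u=\sum_{a=1}^3\sum_{a'=0}^1s_{(4,a,a')}(x_1,x_2,x_3)\,x_4^{4-a-a'} .
\]
We find $f_0=24+10+27+15+24+15=115$, $f_1=4+3+2=9$ and $f_2=f_3=0$. Hence
\[
\kappa=115-9\cdot9=34=2\cdot17 .
\]

\medskip\noindent\textbf{Case $A_{n-1}$, $n\geq11$.} Take $M=T$, $L/Q=Fl(k,k+1)$ and $\Sch_u=s_\mu(x_1,\ldots,x_k)$, where $\mu$ is a partition of $n-1$ with three parts. For $k=4$, Weyl's dimension formula gives
\[
\kappa=s_\mu(1^4)-n\,s_\mu(1^3)=s_\mu(1^3)\Big(\frac{(\mu_1+3)(\mu_2+2)(\mu_3+1)}6-n\Big).
\]
We use the following instances, where $a\geq5$.
\begin{center}
\begin{tabular}{|c|c|c|l|}
\hline
$\mu$ & $n$ & $k$ & $\kappa$\\ \hline
$(4,3,3)$ & $11$ & $4$ & $70-11\cdot3=37$\\
$(4,4,4)$ & $13$ & $5$ & $490-13\cdot35+78=113$\\
$(a,4,3)$ & $a+8$ & $4$ & $(3a+4)\,s_\mu(1^3)$\\
$(a,5,5)$ & $a+11$ & $4$ & $2(3a+5)\,s_\mu(1^3)$\\ \hline
\end{tabular}
\end{center}

\section{Proof of Theorem \ref{main}}

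Theorem \ref{criterion} and the computations of \S6 give all the rows of Table \ref{table}. In particular they settle types $E_7$ and $E_8$. For each remaining root system it suffices to find a subdiagram and a value of $\kappa$ with a prime factor greater than $h$.

The prime $17$ works for $A_9$. The prime $37$ works for $B_n$ and $C_n$ with $8\leq n\leq10$. The prime $19$ works for $D_n$ with $7\leq n\leq10$.

Now let $\Phi$ be of type $A_{n-1}$, $B_n$, $C_n$ or $D_n$ with $n\geq11$. Its diagram contains $A_{n-1}$, and $h\leq2n$. For $n\leq18$ we use the prime $37$ from $A_{10}$, and for $19\leq n\leq56$ we use the prime $113$ from $A_{12}$.

For $n\geq57$, Nagura's theorem \cite{Nag} gives a prime $p$ with
\[
2n<p\leq\tfrac65\cdot2n\leq3n-28 .
\]
Write $p=3a+4$ or $p=3a+5$. Then $a\geq5$ and $a+11\leq n$. So one of the last two rows of the table at the end of \S6 provides a subdiagram of $A_{n-1}$ and a nonzero $\kappa$ divisible by $p$. By Theorem \ref{criterion}, $p$ is exceptional. \qed

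\begin{thebibliography}{ABBGM}
\bibitem[AR1]{AR1} P.~Achar and S.~Riche, \emph{Modular perverse sheaves on flag varieties, II: Koszul duality and formality}, Duke Math. J. 165 (2016).
\bibitem[AR2]{AR2} P.~Achar and S.~Riche, \emph{Reductive groups, the loop Grassmannian, and the Springer resolution}, Invent. Math. 214 (2018).
\bibitem[AR3]{AR3} P.~Achar and S.~Riche, \emph{A geometric Steinberg formula}, Transform. Groups 28 (2023).
\bibitem[AJS]{AJS} H.~H. Andersen, J.~C. Jantzen and W.~Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).
\bibitem[ABBGM]{ABBGM} S.~Arkhipov, A.~Braverman, R.~Bezrukavnikov, D.~Gaitsgory and I.~Mirkovi\'c, \emph{Modules over the small quantum group and semi-infinite flag manifold}, Transform. Groups 10 (2005).
\bibitem[BT]{BT} J.~Baine and D.~Tubbenhauer, \emph{Torsion proliferation}, arXiv:2609.31781.
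\bibitem[Fie]{Fie} P.~Fiebig, \emph{An upper bound on the exceptional characteristics for Lusztig's character formula}, J. Reine Angew. Math. 673 (2012).
\bibitem[GL]{GL} S.~Gaussent and P.~Littelmann, \emph{LS galleries, the path model, and MV cycles}, Duke Math. J. 127 (2005).
\bibitem[Jan]{Jan} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[JMW]{JMW} D.~Juteau, C.~Mautner and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Kat]{Kat} S.~Kato, \emph{On the Kazhdan--Lusztig polynomials for affine Weyl groups}, Adv. Math. 55 (1985).
\bibitem[Kly]{Kly} A.~A. Klyachko, \emph{Orbits of a maximal torus on a flag space}, Funct. Anal. Appl. 19 (1985).
\bibitem[Lus]{Lus} G.~Lusztig, \emph{Some problems in the representation theory of finite Chevalley groups}, Proc. Sympos. Pure Math. 37 (1980).
\bibitem[MR]{MR} C.~Mautner and S.~Riche, \emph{Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. 20 (2018).
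\bibitem[NT]{NT} P.~Nadeau and V.~Tewari, \emph{Divided symmetrization and quasisymmetric functions}, Selecta Math. 27 (2021).
\bibitem[Nag]{Nag} J.~Nagura, \emph{On the interval containing at least one prime number}, Proc. Japan Acad. 28 (1952).
\bibitem[Pat]{Pat} L.~Patimo, \emph{The hard Lefschetz theorem in positive characteristic for the flag varieties}, Int. Math. Res. Not. (2018).
\bibitem[RW]{RW} S.~Riche and G.~Williamson, \emph{A simple character formula}, Ann. H. Lebesgue 4 (2021).
\bibitem[Spe]{Spe} L.~Speyer, \emph{The minimal counterexample to James's conjecture}, arXiv:2601.08218.
\bibitem[W1]{W1} G.~Williamson, \emph{Schubert calculus and torsion explosion}, with a joint appendix with A.~Kontorovich and P.~J. McNamara, J. Amer. Math. Soc. 30 (2017).
\bibitem[W2]{W2} G.~Williamson, \emph{On torsion in the intersection cohomology of Schubert varieties}, J. Algebra 475 (2017).
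\end{thebibliography}

\end{document}
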